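# The 1-characters determine a solvable group up to a normal subgroup of bounded Fitting height

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finite group is determined by its 1-, 2-, and 3-characters, but not by its ordinary character table. It is shown here that two solvable groups with the same ordinary table become isomorphic after normal subgroups of absolutely bounded Fitting height are factored out. There is a corresponding result for all finite groups, with a bound depending only on the largest alternating section.

## 1. Introduction

For conjugacy classes $X,Y,Z$ of a finite group $G$, the *class multiplication constant* $a_{XYZ}$ is the number of ways of writing a given element of $Z$ as $xy$ with $x\in X$ and $y\in Y$. These integers carry the same information as the character table. The *Fitting subgroup* $F(G)$ is the largest nilpotent normal subgroup. The *Fitting series* is defined by $F_0(G)=1$ and $F_{i+1}(G)/F_i(G)=F(G/F_i(G))$.

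Brauer [Br] asked what must be added to the character table in order to determine the group. Dade [D] showed that the power maps are not enough. Formanek and Sibley [FS] proved that the group determinant suffices, and Hoehnke and Johnson [HJ] reduced this to the irreducible $k$-characters of Frobenius with $k\le3$. Those with $k\le2$ do not suffice [JS].

These results leave open how much of the multiplication is already present in the 1-characters. The table is known to determine many invariants, among them the lattice of normal subgroups and the chief factors ([KS]; see [NS, Theorem 4.1]). It also separates the members of certain special families, such as the split metacyclic groups [HS]. On the other hand, it does not determine the derived length of a solvable group [M], and the 408,641,062 groups of order 1536 have only 20,540,010 tables [CGS].

The information lost might be expected to accumulate from one Fitting layer to the next. The result below shows that it does not. The table of a solvable group determines the multiplication of a quotient whose kernel lies in a fixed term of the Fitting series.

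## 2. 1-characters

For $m\ge5$, let $\Gamma_m$ be the class of finite groups with no section isomorphic to the alternating group $A_m$. Every finite group lies in some $\Gamma_m$, and every solvable group lies in $\Gamma_5$.

**Theorem.** *For each $m$ there is a constant $c=c(m)$ with the following property. To the character table of any group in $\Gamma_m$ one can attach a finite group $\Pi$ such that every group $G$ with this table has a normal subgroup $M\ge F(G)$ satisfying*
$$G/M\cong\Pi,\qquad \ell(M/F(G))\le c .$$
*In particular, for solvable groups $M/F(G)$ has absolutely bounded derived length. There is also an absolute constant $p_0$ such that, for solvable groups whose order has no prime divisor below $p_0$, the group $M/F(G)$ can be taken to be metabelian.*

The *length* $\ell$ is defined as follows. Let $D(N)$ be the smallest normal subgroup of $N$ for which $N/D(N)$ is a direct product of an abelian group and nonabelian simple groups. Then $\ell(N)$ is the least $k$ with $D^k(N)=1$. For solvable groups this is the derived length. Length does not increase on passing to normal subgroups or quotients, and it is subadditive in extensions. The length of a subdirect product is the largest length of a factor.

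The proof has seven steps. The central one is (ii), which recovers a linear group from three of its orbits. Such orbits need not exist on a chief factor. Steps (iii) and (iv) allow a chief factor to be replaced by a permutation module, and (v) and (vi) show that the required orbits can then be found.

Throughout, actions are on the right, logarithms are to base 2, and "bounded" and $O(\cdot)$ refer to bounds depending only on $m$. The classification of finite simple groups is needed only for nonsolvable groups.

**(i)** A *$G$-group* is a finite group on which $G$ acts by automorphisms. A *matching* of a $G$-group $V$ with a $\tilde G$-group $\tilde V$ is a bijection $X\mapsto\tilde X$ between their orbits that preserves the constants $a_{XYZ}$, now defined for orbits. Equivalently, it is an algebra isomorphism $(\mathbb CV)^G\to(\mathbb C\tilde V)^{\tilde G}$ taking orbit sums to orbit sums.

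A matching extends to invariant subsets. It preserves $\{1\}$, cardinalities, inverses and products of such subsets, and hence it preserves invariant subgroups.

Suppose that $G$ and $\tilde G$ have the same character table. The bijection between their classes is then a matching. Corresponding quotients again have the same table, so corresponding normal sections are matched. The subgroups $O_p$ correspond, and therefore so do the Fitting subgroups. If $G\in\Gamma_m$ then $\tilde G\in\Gamma_m$, since the composition factors agree [NS, Theorem 4.1].

*The centralizers of corresponding chief factors correspond.*

To see this we may assume that the factor $V$ is a minimal normal subgroup. If $V$ is nonabelian, its centralizer is the largest normal subgroup meeting it trivially. If $V$ is a $p$-group, then $O_p(G/C_G(V))=1$, so a normal subgroup centralizes $V$ exactly when all its $p'$-elements do. The table identifies the classes of $p'$-elements [I, Theorem 8.21]. For such an element,
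$$|C_V(g)|=|C_G(g)|\,/\,|C_{G/V}(gV)|,$$
and the right side is given by the table.

**(ii)** Let $V$ be an abelian $G$-group and put $K=G/C_G(V)$. Call $(v_1,v_2,v_3)$ a *free triple* if the map
$$K^3\to V,\qquad (a,b,c)\mapsto v_1^av_2^bv_3^c$$
is injective.

*Let $V$ and $\tilde V$ be matched abelian groups, and suppose that $V$ has a free triple.*

*(a) If $\tilde V$ also has a free triple, then $G/C_G(V)\cong\tilde G/C_{\tilde G}(\tilde V)$.*

*(b) If $V$ is irreducible, then $\tilde V$ has a free triple.*

Let $X_i$ be the orbit of $v_i$, so that $|X_i|=|K|$. For $i<j$ and $a\in K$, let $Y_{ij}(a)$ be the orbit of $v_i^av_j^{-1}$. These orbits cover $X_iX_j^{-1}$. They are distinct for distinct $a$. Indeed, $v_i^av_j^{-1}=(v_i^bv_j^{-1})^g$ gives $v_i^av_j^g=v_i^{bg}v_j$, so that $g=1$ and $a=b$.

Moreover,
$$Y_{13}(c)\subseteq Y_{12}(a)\,Y_{23}(b)\quad\Longrightarrow\quad c=ab. \tag{1}$$
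For the inclusion yields $g,h\in K$ with $v_1^cv_2^gv_3^h=v_1^{ag}v_2^{bh}v_3$, and then $h=1$, $g=b$ and $c=ab$.

Now pass to $\tilde V$. For $x_i\in\tilde X_i$ and $x_j\in\tilde X_j$, let $\kappa_{ij}(x_i,x_j)$ be the unique $a\in K$ for which $x_ix_j^{-1}$ lies in the orbit matched with $Y_{ij}(a)$. The function $\kappa_{ij}$ is $\tilde G$-invariant and takes every value. By transitivity it is surjective in each variable separately. Since $|\tilde X_i|=|K|$, it is bijective in each variable. From (1) we get
$$\kappa_{12}(x_1,x_2)\,\kappa_{23}(x_2,x_3)=\kappa_{13}(x_1,x_3).$$

Fix $z\in\tilde X_3$ and put $\pi_i(x)=\kappa_{i3}(x,z)$ for $i=1,2$. Then $\kappa_{12}(x_1,x_2)=\pi_1(x_1)\pi_2(x_2)^{-1}$. Invariance under $h\in\tilde G$ gives
$$\pi_1(x_1)^{-1}\pi_1(x_1^h)=\pi_2(x_2)^{-1}\pi_2(x_2^h).$$
The common value $\varphi(h)$ is independent of $x_1$ and $x_2$. Thus $\pi_i(x^h)=\pi_i(x)\varphi(h)$, and $\varphi\colon\tilde G\to K$ is a homomorphism. It is onto by transitivity.

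The kernel of $\varphi$ is the pointwise stabilizer of $\tilde X_1$. It also fixes $\tilde X_2$ and $\tilde X_3$ pointwise, because $\kappa_{12}$ and $\kappa_{13}$ are injective in the second variable.

Hence $K$ is a quotient of $\tilde G/C_{\tilde G}(\tilde V)$, and (a) follows by symmetry.

In (b) we may assume that $v_1\ne1$. Then $X_1$ generates $V$, so $\tilde X_1$ generates $\tilde V$, and $\ker\varphi=C_{\tilde G}(\tilde V)$. Since $|\tilde X_1\tilde X_2\tilde X_3|=|K|^3$, representatives of the $\tilde X_i$ form a free triple.

**(iii)** A *system* of a $G$-group $V$ is a set $\Omega=\{W_1,\dots,W_n\}$ of subgroups, permuted transitively by $G$, such that $V=W_1\times\dots\times W_n$. The next statement is a group-theoretic form of Egawa's characterization of Hamming graphs by their parameters [E]. We give a direct proof.

*Let $V$ and $\tilde V$ be matched chief factors. For every system $\{W_1,\dots,W_n\}$ of $V$ there is a system $\{\tilde W_1,\dots,\tilde W_n\}$ of $\tilde V$ such that $\bigcup W_i$ is matched with $\bigcup\tilde W_i$.*

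Put $q=|W_1|$, and let $S\subseteq\tilde V$ be the set matched with $\bigcup W_i\setminus\{1\}$. It has $n(q-1)$ elements, generates $\tilde V$, and is closed under inversion and conjugation. By a *factorization* of $v$ we mean a pair $(s,t)\in S\times S$ with $st=v$. Counting in $V$ shows that:

- an element of $S$ has exactly $q-2$ factorizations;
- an element of $SS$ outside $S\cup\{1\}$ has exactly two.

Join $x,y\in S$ when $xy^{-1}\in S$. This gives a graph of valency $q-2$, and we claim that its components are complete.

Suppose that $x,z$ are distinct nonadjacent vertices with a common neighbour $y$. The two factorizations of $xz^{-1}$ are $(x,z^{-1})$ and $(xy^{-1},yz^{-1})$. So $y$ is the only common neighbour of $x$ and $z$. Since $(xz^{-1}x^{-1},x)$ is also a factorization, we have
$$z=x^{-1}\quad\text{or}\quad z=x^{-1}y .$$
Thus each neighbour of $y$ is nonadjacent to at most two other neighbours of $y$. Of the $q-4$ neighbours of $y$ other than $x$ and $z$, at most two can fail to be adjacent to both. For $q\ge7$ this produces a second common neighbour, a contradiction.

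For $q<7$ the group $\tilde V$ is elementary abelian. If $z=x^{-1}$, the characteristic is odd and $x^2$ has the three factorizations $(x,x)$, $(xy^{-1},xy)$ and $(xy,xy^{-1})$, which is impossible. So $y=xz$, and each neighbour of $y$ is nonadjacent to at most one other. If $q=5$, the third neighbour of $y$ is a second common neighbour. If $q=4$, then $xz^{-1}=y\in S$. If $q\le3$, then $y$ does not have two neighbours. Each case is contradictory, so the claim holds.

There are therefore $n$ components, each with $q-1$ vertices. If $x,y$ are distinct vertices of one component, then $xy^{-1}$ is adjacent to both $x$ and $y^{-1}$. Hence a component together with $1$ is a subgroup $\tilde W_i$. For $q=2$ this is immediate, since $\tilde V$ then has exponent 2.

If $x,y$ lie in different components, then $xy\notin S\cup\{1\}$. Its factorizations $(y,y^{-1}xy)$ and $(xyx^{-1},x)$ both differ from $(x,y)$, so they coincide. Thus $x$ and $y$ commute. The $\tilde W_i$ generate a group of order $q^n$, so their product is direct. They are permuted by $\tilde G$, and transitively because $\tilde V$ is a chief factor. This proves the statement.

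A subgroup contained in the union of the members of a system lies in a single member. Consequently the correspondence just obtained is a bijection between the systems of $V$ and those of $\tilde V$, and it preserves refinement.

**(iv)** For an abelian group $A$ and a $G$-set $\Omega$, let $A^\Omega$ be the direct power on which $G$ acts by permuting coordinates.

*Let $U\times V$ and $\tilde U\times\tilde V$ be matched, with the invariant subgroups $U,V$ corresponding to $\tilde U,\tilde V$. Suppose that $V,\tilde V$ are chief factors with corresponding systems $\Omega=\{W_1,\dots,W_n\}$ and $\tilde\Omega$. Let $r$ be the number of $G$-orbits on $\bigcup W_i$, and let $A$ be an abelian group of order at most $r$. Then the matching of $U$ with $\tilde U$ extends to a matching of $U\times A^\Omega$ with $\tilde U\times A^{\tilde\Omega}$ in which $A^\Omega$ corresponds to $A^{\tilde\Omega}$.*

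Let $X_0=\{1\},X_1,\dots,X_{r-1}$ be the orbits on $\bigcup W_i$. Say that the elements of $X_a$ have *colour* $a$. Let $e_a\in\mathbb CW_i$ be the sum of $X_a\cap W_i$. These are the orbit sums of the stabilizer of $W_i$, so they span a subalgebra $R$ of the centre of $\mathbb CW_i$. In particular $R\cong\mathbb C^r$. We use the basis $(e_a)$ to identify the algebras belonging to different $i$.

The same algebra $R$ arises on the other side. Indeed, for $a,b\ge1$, the product $e_ae_b$ can be read off from the part of the product of the orbit sums of $X_a$ and $X_b$ that is supported on $\bigcup W_i$.

Write $\mathbb C[U\times V]=\mathbb CU\otimes\mathbb CW_1\otimes\dots\otimes\mathbb CW_n$. For a linear map $\theta\colon R\to R$, let $\theta_i$ act on the factor $\mathbb CW_i$, as $\theta$ on $R$ and as zero on the orthogonal complement of $R$. The operators
$$\Sigma(\theta)=\theta_1+\dots+\theta_n,\qquad P(\theta)=\theta_1\cdots\theta_n$$
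commute with $G$, and so act on the algebra of invariants. The same definitions apply on the other side.

We show that the matching intertwines the two versions of $P(\theta)$, for every $\theta$. The operators used for this belong to the Terwilliger algebra [T].

The maps $\theta$ for which $\Sigma(\theta)$ is intertwined form a Lie subalgebra $\mathfrak g$ of $\operatorname{End}(R)$. Let $E_{ab}$ be the matrix unit taking $e_b$ to $e_a$. The operator $\Sigma(E_{00})$ multiplies a group element by the number of its trivial coordinates in $V$. The sets $U(\bigcup W_i)^k$ are matched with their counterparts for all $k\ge0$, so $E_{00}\in\mathfrak g$.

For $a\ge1$, multiplication by the orbit sum of $X_a$ is also intertwined. Its commutator with $\Sigma(E_{00})$ is
$$\Sigma(E_{a0}-n_aE_{0a^*}),\qquad\text{where } X_{a^*}=X_a^{-1},\quad n_a=|X_a|/n .$$
A further commutator with $E_{00}$ separates the two terms. So $\mathfrak g$ contains every $E_{a0}$ and every $E_{0a}$, and hence $\mathfrak g=\operatorname{End}(R)$.

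Since the $\theta_i$ commute, Newton's identities express $P(\theta)$ as a universal polynomial in $\Sigma(\theta),\Sigma(\theta^2),\dots,\Sigma(\theta^n)$. Thus $P(\theta)$ is intertwined.

The *pattern* of an element of $U\times V$ consists of its $U$-coordinate and the colours of its other coordinates. A *pattern sum* is the sum of all elements whose patterns lie in a given $G$-orbit. The operator $P(\mathrm{id}_R)$ replaces an element by the average of the elements with the same pattern. So it takes each orbit sum to a positive multiple of a pattern sum, and every pattern sum arises in this way. It follows that the matching takes pattern sums to pattern sums.

Identify the elements of $A$ with distinct basis vectors $e_a$, the identity being $e_0$. This makes $\mathbb CA$ a subspace of $R$ and gives a $G$-equivariant linear embedding
$$\iota\colon\mathbb C[U\times A^\Omega]\to\mathbb CU\otimes R^{\otimes n}.$$
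It takes the orbit sums onto those pattern sums that use only colours from $A$. These are the pattern sums fixed by $P(\varepsilon)$, where $\varepsilon$ is the coordinate projection of $R$ onto $\mathbb CA$. We thus obtain a bijection between the orbits on $U\times A^\Omega$ and those on $\tilde U\times A^{\tilde\Omega}$. It extends the matching on $U$, and it takes $A^\Omega$ to $A^{\tilde\Omega}$.

It remains to compare products. The group algebra $\mathbb CA$ is isomorphic to $\mathbb C^{|A|}$, so it has a multiplicative linear embedding $\alpha$ in $R\cong\mathbb C^r$, not necessarily unital. Extend $\alpha$ to a linear endomorphism of $R$, and choose $\beta\in\operatorname{End}(R)$ such that $\beta\alpha$ is the identity on $\mathbb CA$. Then
$$\iota(fg)=P(\beta)\bigl(P(\alpha)\iota(f)\cdot P(\alpha)\iota(g)\bigr).$$
For invariant $f$ and $g$, every operation on the right is respected by the original matching. The new bijection is therefore a matching.

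**(v)** By [BCP] there is a constant $b=b(m)$ such that every primitive permutation group of degree $n\ge2$ in $\Gamma_m$ has order at most $n^b$. For solvable groups this is Pálfy's theorem [P].

Let $g\ne1$ be an element of such a group. Its normal closure is transitive and is generated by at most $b\log n$ conjugates of $g$. The supports of these conjugates cover all the points. Hence the number $\operatorname{cyc}(g)$ of cycles of $g$ satisfies
$$n-\operatorname{cyc}(g)\ge \frac{n}{2b\log n}. \tag{2}$$
Fix an integer $d\ge2$ such that
$$n^bd^{-n/(2b\log n)}\le\tfrac12\quad\text{and}\quad d^{\,n-1}\ge2n^b\qquad\text{for all }n\ge2 .$$
Then at least half of the $d$-colourings of the points have trivial stabilizer, and these form at least $d$ orbits.

It follows, by an argument familiar from work on base sizes [S, GSS], that every transitive group in $\Gamma_m$ has a $d$-colouring with trivial stabilizer. Take a minimal block of size greater than one, possibly the whole set. Choose colourings $c_1,\dots,c_d$ of this block lying in distinct regular orbits of the primitive group induced on it. By induction, $d$-colour the set of blocks so that the group induced on that set has trivial stabilizer. On each block of colour $a$ put a translate of $c_a$. An element preserving the result fixes every block, and then fixes every point.

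Call a group $L$ of automorphisms of an abelian group $W$ *sparse* if $(d|L|)^6$ is less than $|W|$ and less than $|W:C_W(g)|$ for all $1\ne g\in L$.

*Let $G\in\Gamma_m$, and let $V$ be an abelian $G$-group with a system $\{W_1,\dots,W_n\}$. If the group $L$ induced on $W_1$ by its stabilizer is sparse, then $V$ has a free triple.*

Write $V$ additively. Choose $w_{ia}\in W_1$, for $1\le i\le3$ and $1\le a\le d$, independently and uniformly at random. Consider the map
$$(\{1,\dots,d\}\times L)^3\to W_1,\qquad (a_i,l_i)_{i=1}^3\mapsto\sum_i w_{ia_i}^{\,l_i}. \tag{3}$$
Take two distinct arguments, say with $(a_i,l_i)\ne(a_i',l_i')$, and fix all the random elements except $w_{ia_i}$. If $a_i\ne a_i'$, at most one value of $w_{ia_i}$ makes the two images equal. If $a_i=a_i'$, at most $|C_{W_1}(l_il_i'^{-1})|$ values do. There are at most $(d|L|)^6$ pairs of arguments, so (3) is injective for some choice of the $w_{ia}$.

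Choose $t_j\in G$ with $W_j=W_1^{t_j}$. Let $\gamma$ be a $d$-colouring of $\{1,\dots,n\}$ with trivial stabilizer in the induced permutation group, and put
$$v_i=\sum_j w_{i\gamma(j)}^{\,t_j}\qquad(i=1,2,3).$$
If $g\in G$ takes $W_k$ to $W_j$, then the $W_j$-coordinate of $v_i^g$ is $w_{i\gamma(k)}^{\,lt_j}$, where $l\in L$ is induced by $t_kgt_j^{-1}$.

By the injectivity of (3), the sum $v_1^{g_1}+v_2^{g_2}+v_3^{g_3}$ determines the pair $(\gamma(k),l)$ for every $g_i$ and every $j$. The colours determine how $g_i$ permutes the system. The elements $l$ then determine how $g_i$ acts on $V$. So the triple is free.

**(vi)** *Let $L\in\Gamma_m$ be an irreducible primitive linear group on a finite vector space $W$ over $\mathbb F_p$. Then $L$ is sparse or has bounded length. If $L$ is solvable and not sparse, it has normal subgroups $Z\le C$ with $Z$ and $L/C$ cyclic and $|C:Z|$ bounded.*

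We use the following facts about a nonabelian simple group $T\in\Gamma_m$. By the classification, $T$ has bounded order or is of Lie type of bounded rank.

- Boundedly many conjugates of any nonidentity element generate $T$ [GS].
- We have $|\operatorname{Aut}T|\le|T|^2$, and $\operatorname{Out}T$ is solvable of derived length at most 3.
- If a quasisimple cover of $T$ has a nontrivial absolutely irreducible representation of degree at most $e$ over $\mathbb F_Q$, then $|T|\le Q^{O(\log e)}$.

For the last fact we may suppose that $T$ is of Lie type over $\mathbb F_{q_0}$, so that $|T|\le q_0^{O(1)}$. In cross characteristic the Landazuri–Seitz bounds give $q_0=O(e)$ [KL, Theorem 5.3.9]. In the defining characteristic, Steinberg's tensor product theorem gives $q_0\le Q^{O(\log e)}$ [KL, Proposition 5.4.6 and Remark 5.4.7].

By primitivity, every normal subgroup of $L$ is homogeneous on $W$. Let $Z$ be a maximal abelian normal subgroup. It spans a field, so it is cyclic and its nonidentity elements fix no nonzero vector. Put $C=C_L(Z)$. Then $L/C$ embeds in the automorphism group of this field.

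Let $B=F(C)$, and let $E=T_1\cdots T_k$ be the product of the components of $C$. Every abelian subgroup of $C$ that is normal in $L$ lies in $Z$. Hence $Z(B)=Z$. Also $B$ has class at most 2: if its class were $h\ge3$, then $\gamma_{h-1}(B)$ would be abelian and noncentral. Since $BE$ is the generalized Fitting subgroup of $C$, we have $C_C(BE)=Z$.

An irreducible $\mathbb F_p[BE]$-constituent of $W$ is faithful. Let $\mathbb F_Q$ be its endomorphism field and $e$ its dimension over that field. Then $|W|\ge Q^e$, and both $|Z|$ and $|L:C|$ are at most $Q$. If $e=1$ then $C=Z$ and there is nothing more to prove, so assume $e\ge2$.

The constituent is a tensor product of absolutely irreducible modules for $B,T_1,\dots,T_k$. As $B$ is a $p'$-group of class at most 2, its factor has degree $|B:Z|^{1/2}$. Therefore
$$|B:Z|\le e^2,\qquad k\le\log e .$$
At most $|\operatorname{Aut}(B/Z)|\,|\operatorname{Hom}(B/Z,Z)|\le2^{O(\log^2e)}$ automorphisms of $B$ are trivial on $Z$. The group $C/Z$ acts faithfully on $B\times E/Z(E)$. With the facts above, this gives
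$$|L|\le Q^{O(\log^2e)}. \tag{4}$$

Next let $1\ne g\in L$. We claim that $O(\log e)$ conjugates of $g$ generate a subgroup with no nonzero fixed vector. This is clear for $g\in Z$. There are three other cases.

- If $g\notin C$, then some commutator $[g,z]$ with $z\in Z$ is a nonidentity element of $Z$.
- If $g\in C$ does not centralize $B$, then some $[g,x]$ or $[[g,x],y]$ with $x,y\in B$ is a nonidentity element of $Z$.
- Otherwise $g$ acts nontrivially on $E/Z(E)$, and some $[[g,x],y]$ with $x,y\in E$ is a noncentral element of a component $T_i$. Boundedly many conjugates of this element generate $T_i$. At most $k$ conjugates of $T_i$ generate a nontrivial normal subgroup of $L$, which has no nonzero fixed vector.

The claim follows, and hence
$$|W:C_W(g)|\ge|W|^{1/O(\log e)}\ge Q^{\,e/O(\log e)} .$$
Comparison with (4) shows that $L$ is sparse unless $e$ is bounded.

If $e$ is bounded, the subgroup $C_0$ of $C$ that centralizes $B$ and normalizes every $T_i$ has bounded index in $C$. Moreover $C_0/ZE$ embeds in $\prod\operatorname{Out}(T_i/Z(T_i))$. So $L$ has bounded length. If $L$ is solvable then $C_0=Z$, which gives the last assertion.

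**(vii)** We now prove the theorem. Fix $G\in\Gamma_m$ and write
$$V=\operatorname{Soc}(G/\Phi(G))=V_1\times\dots\times V_t,$$
where the $V_j$ are minimal normal subgroups of $G/\Phi(G)$.

We have $C_G(V)=F(G)$. Indeed, by Gaschütz's theorems $F(G)/\Phi(G)$ is the abelian part of $V$ and has a complement in $G/\Phi(G)$. The centralizer of $V$ meets this complement in a normal subgroup of $G/\Phi(G)$ that contains no minimal normal subgroup, and is therefore trivial.

Let $\tilde G$ range over the groups with the same character table as $G$, including $G$ itself, and fix an identification of the tables for each. By (i), $V$ is matched with a section $\tilde V=\tilde V_1\times\dots\times\tilde V_t$ whose centralizer is $F(\tilde G)$. Choose $n_0$ so that
$$(dn^b)^6<2^{\,n/(2b\log n)}\qquad\text{for all }n>n_0 .$$

For each $j$ we shall construct an abelian $G$-group $V_j^\sharp$ and, for each $\tilde G$, a counterpart $\tilde V_j^\sharp$. All of them will have free triples.

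Let $\Omega_0$ be a system of $V_j$ with as many members as possible. By (iii), the corresponding system $\tilde\Omega_0$ has the same property. Let $\tilde L$ be the group induced on a member of $\tilde\Omega_0$ by its stabilizer. If $V_j$ is abelian, then $\tilde L$ is irreducible and primitive. Otherwise the members of $\tilde\Omega_0$ are simple, and $\tilde L$ is almost simple, of length at most 4.

*Case 1: $V_j$ is abelian, and $\tilde L$ is sparse for at least one $\tilde G$.* For that group, $\tilde V_j$ has a free triple by (v). By (ii)(b) the same holds for every $\tilde G$. Put $V_j^\sharp=V_j$ and $\tilde V_j^\sharp=\tilde V_j$.

*Case 2: otherwise.* By (vi), $\tilde L$ has bounded length for every $\tilde G$. Take a maximal chain of successively coarser systems from $\Omega_0$ to $\{V_j\}$. Let $\Omega$ be the last one for which
$$s=|\Omega_0|/|\Omega|\le d^6n_0 .$$
An element of a member of $\Omega$ can have any number from $0$ to $s$ of nontrivial $\Omega_0$-coordinates. So $G$ has at least $s+1$ orbits on the union of the members of $\Omega$. Put $V_j^\sharp=A^\Omega$ and $\tilde V_j^\sharp=A^{\tilde\Omega}$, where $A$ is chosen as follows.

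- If $\Omega=\{V_j\}$, take $A=1$. There is a free triple trivially.
- If $\Omega\ne\{V_j\}$ and $s\ge d^6$, take $A$ cyclic of order $d^6+1$. The coordinate subgroups form a system of $A^\Omega$. The group induced on each is trivial, and hence sparse. So there is a free triple by (v).
- If $\Omega\ne\{V_j\}$ and $s<d^6$, take $|A|=2$. The next system in the chain divides $\Omega$ into blocks $\Delta$ of size $n>n_0$. By maximality of the chain, the group induced on a block is primitive. By (2) and the choice of $n_0$ it is sparse on $A^\Delta$. Apply (v) to the system formed by the subgroups $A^\Delta$.

By (iii), the corresponding chain in $\tilde V_j$ is also maximal, and its systems have the same cardinalities. Thus the same argument gives a free triple in $\tilde V_j^\sharp$.

In Case 2 we always have $|A|\le s+1$. We may therefore apply (iv) to these factors one after another, obtaining a matching of
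$$V^\sharp=\prod_jV_j^\sharp\qquad\text{with}\qquad\tilde V^\sharp=\prod_j\tilde V_j^\sharp .$$
Both groups are abelian. Both have free triples, obtained by combining free triples of the factors. Let $M$ and $\tilde M$ be the kernels of the two actions. By (ii)(a),
$$\tilde G/\tilde M\cong G/M .$$
The right side does not depend on $\tilde G$, and we take it as $\Pi$.

It remains to bound the kernels. Let $\tilde M_j$ be the kernel of the action on $\tilde V_j^\sharp$, and let $\tilde C_j=C_{\tilde G}(\tilde V_j)$. In Case 1 these are equal.

In Case 2, $\tilde M_j$ is the kernel of the action on $\tilde\Omega$. Let $\tilde N_j$ be the kernel of the action on $\tilde\Omega_0$. Then $\tilde M_j/\tilde N_j$ is a subdirect product of permutation groups of degree $s\le d^6n_0$. Also $\tilde N_j/\tilde C_j$ is a subdirect product of normal subgroups of copies of $\tilde L$. So $\tilde M_j/\tilde C_j$ has bounded length.

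Since $\bigcap\tilde C_j=F(\tilde G)$, we have $\tilde M\ge F(\tilde G)$, and $\tilde M/F(\tilde G)$ is a subdirect product of normal subgroups of the groups $\tilde M_j/\tilde C_j$. Its length is therefore bounded, as required.

Finally, suppose that $G$ is solvable and that all prime divisors of $|G|$ are sufficiently large. In Case 2, both $s$ and the index $|C:Z|$ of (vi) are bounded divisors of $|G|$, so both equal 1. Then $\tilde M_j=\tilde N_j$ and $\tilde L$ is metacyclic. Hence $\tilde M/F(\tilde G)$ is metabelian. This completes the proof. ∎

From now on put $c=c(5)$. If $G$ is solvable, the theorem shows that $G/F_{c+1}(G)$ is a homomorphic image of every group with the same character table. In particular this holds for every group with the same integral group ring.

The theorem also limits the phenomenon found by Mattarei [M]. *If two solvable groups have the same character table, then the derived lengths of their quotients by the Fitting subgroup differ by at most $c$.* Indeed, both lie between $\ell(\Pi)$ and $\ell(\Pi)+c$.

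In an inverse limit the bounded kernel can disappear. A compact connected group is known to be determined by the way products of its irreducible characters decompose ([Mc, H]; see also [KLV]). The theorem gives a totally disconnected counterpart.

**Corollary.** *Let $G$ be a finitely generated prosolvable group with no nontrivial pronilpotent closed normal subgroup, and let $H$ be a profinite group. Suppose that some bijection between their continuous irreducible characters preserves the multiplicities in products. Then $G\cong H$.*

*Proof.* Open normal subgroups correspond to finite nonempty sets of irreducible characters that are closed under taking constituents of products. Corresponding finite quotients of $G$ and $H$ have the same character table, since the columns of the table are the homomorphisms from the character ring to $\mathbb C$. In particular their Fitting series correspond.

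As $N_1$ ranges over the open normal subgroups of $G$, the preimages of the groups $F_{c+1}(G/N_1)$ form a directed family. Their intersection is a closed normal subgroup whose lower pronilpotent series has length at most $c+1$. By hypothesis it is trivial. By compactness, every open normal subgroup $N$ therefore contains some $N_1$ with $F_{c+1}(G/N_1)\le N/N_1$. The same then holds in $H$.

Apply the theorem to $G/N_1$ and the corresponding quotient of $H$. It shows that every finite continuous quotient of either group is a quotient of the other. Since $G$ is finitely generated, this implies $G\cong H$ [RZ, §3.2]. ∎

Unlike the invariants of [HJ], the theorem gives no information about nilpotent groups. Some kernel is unavoidable, as the pairs $D_8\times K$ and $Q_8\times K$ show. I have not tried to optimize $c$, and the proof does not show that the isomorphism $\tilde G/\tilde M\cong G/M$ induces the given bijection of classes. It also leaves open whether $c(m)$ can be taken independent of $m$, and whether the table of a solvable group determines $G/F(G)$ itself.
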